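# Frieze patterns, the Lyndon–Ullman conjecture, and arithmeticity in SL₂(ℚ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lyndon–Ullman conjecture: for rational $q$ with $0<|q|<4$, the matrices $\left(\begin{smallmatrix}1&q\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ never generate a free group. For non-integral $q$ we identify this group as a congruence subgroup. More generally, a finitely generated subgroup of $\mathrm{SL}_2(\mathbb Q)$ containing a nontrivial unipotent is solvable, discrete in $\mathrm{SL}_2(\mathbb R)$, or $S$-arithmetic. We apply this to two questions of Cuntz on frieze patterns.

## 1. Introduction

Put
$$\eta(x)=\begin{pmatrix}x&-1\\1&0\end{pmatrix},\qquad U(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad L(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}.$$
A *$\lambda$-quiddity cycle* over a set $\mathcal R\subset\mathbb C$ is a sequence $(c_1,\dots,c_m)\in\mathcal R^m$ with $\eta(c_1)\cdots\eta(c_m)=\pm I$. These cycles encode tame frieze patterns. Cuntz [Cu] builds them by gluing irreducible cycles. He asks which irreducible cycles occur over a given set (Open Problem 4.1), and which numbers occur as frieze entries (Remark 2.12(c)).

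For a cyclic group $\mathcal R=\alpha\mathbb Z$, Mabilat [Ma] showed that the only irreducible cycles are the quadrilaterals $(x,0,-x,0)$ and $(0,x,0,-x)$ when $|\alpha|\ge2$ or $\alpha$ is transcendental. He also studied the case $\alpha^2\in\mathbb Z$. The case $\alpha^2\in\mathbb Q$ leads to a classical problem. Since
$$\eta(x)\eta(y)=-U(x)L(-y),\tag{1}$$
both of Cuntz's questions concern the group
$$\Delta_q=\langle U(q),L(1)\rangle,\qquad q=\alpha^2 .$$

### Previous results

By theorems of Sanov and Brenner, $\Delta_q$ is free for $|q|\ge4$. Whether it can be free for a nonzero rational $q\in(-4,4)$ is a problem of Lyndon and Ullman [LU] from 1969. It is Merzlyakov's Problem 15.83 in the Kourovka Notebook.

Kim and Koberda [KK] conjectured that it is never free, and proved this for numerators at most 27 other than 24. Further families appear in [Sm, BTWZZ]. Yaari [Ya] showed that the number of syllables needed in a relation is unbounded.

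Finite index in $\mathrm{SL}_2(\mathbb Z[1/r])$, where $r$ is the denominator of $q$, was known in computed examples [DFH] and in special families [NB]. For prime $r$, Nyberg-Brodda [NB] conjectured an exact description of $\Delta_q$. Brody, Fisher, Mj and van Limbeek [BFML] derived non-freeness and finite index from the unproved Greenberg–Shalom hypothesis on commensurators.

### New results

**Theorem A.** *If $q\in\mathbb Q$ and $0<|q|<4$, then $\Delta_q$ is not free.*

**Theorem B.** *Let $\Gamma\le \mathrm{SL}_2(\mathbb Q)$ be non-discrete in $\mathrm{SL}_2(\mathbb R)$. Suppose that $\Gamma_0=\Gamma\cap \mathrm{SL}_2(\mathbb Z)$ has critical exponent $\delta>1/2$. Then $\Gamma_0$ has finite index in $\mathrm{SL}_2(\mathbb Z)$.*

*If moreover $\Gamma$ is finitely generated, then it is commensurable with $\mathrm{SL}_2(\mathbb Z[1/r])$, where $r$ is the product of the primes $p$ for which $\Gamma$ is unbounded in $\mathrm{SL}_2(\mathbb Q_p)$.*

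**Corollary C.**

1. *A finitely generated subgroup of $\mathrm{SL}_2(\mathbb Q)$ containing a nontrivial unipotent is solvable, discrete in $\mathrm{SL}_2(\mathbb R)$, or commensurable with some $\mathrm{SL}_2(\mathbb Z[1/r])$.*
2. *If $q=s/r$ is in lowest terms, $r>1$ and $|q|<4$, then*
$$\Delta_q=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in \mathrm{SL}_2(\mathbb Z[1/r]) : a\equiv d\equiv1,\ b\equiv0 \pmod s\right\}.$$

Part 2 proves Nyberg-Brodda's conjecture, for all denominators.

**Corollary D.** *Let $\alpha\neq0$, with $\alpha^2=s/r\in\mathbb Q$ in lowest terms and $r\geq1$.*

1. *There is an irreducible $\lambda$-quiddity cycle over $\alpha\mathbb Z$ other than the quadrilaterals above if and only if $|\alpha|<2$.*
2. *If $|\alpha|<2$ and $r>1$, the set of entries of the frieze patterns of $\lambda$-quiddity cycles over $\alpha\mathbb Z$ is*
$$\alpha\mathbb Z[1/r]\ \cup\ \bigl(\pm1+s\mathbb Z[1/r]\bigr).$$

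We do not treat $\delta\le1/2$, and we do not list the irreducible cycles.

### Method

We count the elements of a dense subgroup that lie in a fixed compact set. The proof of Theorem A (§3) is elementary. It is an analogue, for dense subgroups, of the growth–cogrowth inequality for normal subgroups [JM].

The proof of Theorem B (§§4–7) is independent of §3. It first shows that $\delta=1$, using local entropy averages and a Marstrand-type estimate in the manner of Hochman and Shmerkin [HS]. Selberg's spectral gap then gives finite index.

## 2. Notation and two lemmas

Let $G=\mathrm{SL}_2(\mathbb R)$ act on the hyperbolic plane $\mathbb H$. Let $o=i$, and let $B$ be the ball of radius 1 about $o$. Put
$$|g|=d(o,go)=2\log\|g\|,$$
where $\|g\|$ is the operator norm. We write $\#S$ for cardinality and $X\ll Y$ for $X=O(Y)$.

A non-discrete Zariski dense subgroup of $G$ is dense, because the Lie algebra of its closure is a nonzero ideal. For any subgroup $\Gamma$ and any $\rho$, choosing a maximal 1-separated set of orbit points shows that
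$$\{g\in\Gamma:|g|\le\rho\}\ \text{ is covered by finitely many left $\Gamma$-translates of }\ \{g\in\Gamma:|g|\le1\}.\tag{2}$$

**Lemma 1.** *Let $S,A\subset G$ be finite. Suppose that $So$ lies in a ball of radius 1, and that $|\gamma|\le R$ for all $\gamma\in A$. Then*
$$\#\{(\sigma,\sigma',\gamma,\gamma')\in S^2\times A^2:\ |\gamma^{-1}\sigma^{-1}\sigma'\gamma'|\le1\}\gg e^{-R}(\#S)^2(\#A)^2,$$
*with an absolute constant.*

*Proof.* The points $\sigma\gamma o$ lie in a ball of radius $R+1$. Partition it into $O(e^R)$ sets of diameter at most 1 and apply Cauchy–Schwarz. ∎

The next lemma is a special case of exponential local growth (see [BG]).

**Lemma 2.** *Let $\Gamma\le\mathrm{SL}_2(\mathbb Q)$ be dense in $G$. There is a finite set $F\subset\Gamma$ such that, for every $n$, at least $2^n$ distinct products $g$ of $n$ elements of $F$ satisfy $|g|\le1$.*

*Proof.* Choose $y\in\Gamma$ with non-integral trace in $(-2,2)$. Arbitrarily high powers $y^m$ satisfy $|y^m|<1/2$. For a prime $p$ dividing the denominator of its trace, $y$ has attracting and repelling fixed points $y^\pm\in\mathbb P^1(\mathbb Q_p)$.

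By compactness and density, there are $x_1,\dots,x_k\in\Gamma$ such that every $g$ with $|g|\le 1$ satisfies $|gx_i|<1/2$ for at least two indices $i$. We may also require the points $x_iy^+$ to be distinct from each other and from $y^-$. Indeed, each condition $xy^+=\zeta$ confines $x\in\Gamma$ to a coset of a solvable subgroup, which is nowhere dense in $G$.

For large $m$, ping-pong shows that the elements $x_iy^m$ freely generate a semigroup. If also $|y^m|<1/2$, each product with $|g|\le1$ has at least two extensions by one generator with the same property. ∎

## 3. Proof of Theorem A

Suppose that $\Delta_q$ is free. It is nonabelian, so $u=U(q)$ and $v=L(1)$ form a free basis. One of $uv^{\pm1}$ has trace $2-|q|$ and is therefore elliptic of infinite order. Hence $\Delta_q$ is dense in $G$.

A *syllable* of a reduced word is a maximal power of $u$ or of $v$. Let $N(m)$ be the number of $g\in\Delta_q$ with $|g|\le2$ and at most $m$ syllables. Put
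$$\beta=\limsup_{m\to\infty}\frac{\log N(m)}m .$$
If $r$ is the denominator of $q$, the matrices counted by $N(m)$ have bounded entries in $r^{-m}\mathbb Z$. Thus $\beta<\infty$. Lemma 2 gives $\beta>0$.

By (2), replacing $|g|\le2$ by $|g|\le1$ does not change $\beta$. So, along some sequence $n\to\infty$, there are sets $S$ with
$$\#S=e^{\beta n+o(n)}$$
whose elements satisfy $|\sigma|\le1$, have exactly $n$ syllables, and all end in a power of the same generator.

Fix an integer $M$ such that $K:=(\log M)/5>e^\beta$. Fix $\theta>0$ with $M^{2\theta}<e^\beta$, and put $k=\lfloor\theta n\rfloor$.

Consider the $M^k$ words with $k$ syllables and exponents in $\{1,\dots,M\}$ that begin with the other generator. Since $\|u^j\|,\|v^j\|\le5j$ for $j\geq1$, these words satisfy
$$\sum_\gamma e^{-|\gamma|/2}=\sum_\gamma\|\gamma\|^{-1}\ge\Bigl(\sum_{j=1}^M\frac1{5j}\Bigr)^k\ge K^k .$$
They fall into $O(k)$ classes of the form $R-1<|\gamma|\le R$. One class $A$ therefore has $e^{-R/2}\#A\gg K^k/k$. By Lemma 1, the number $Q$ of quadruples in $S^2\times A^2$ for which
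$$g=\gamma^{-1}\sigma^{-1}\sigma'\gamma'$$
satisfies $|g|\le1$ obeys
$$Q\ge e^{2\beta n-o(n)}K^{2k}.\tag{3}$$

We now bound $Q$ from above. For large $n$, the quadruples with $\sigma=\sigma'$ number at most $M^{2k}\#S\le e^{2\beta n}$.

Suppose that $\sigma$ and $\sigma'$ first differ in their $j$-th syllable. Write
$$\sigma=wx^a\tau,\qquad\sigma'=wx^{a'}\tau',$$
where $x\in\{u,v\}$, $a\ne a'$, and $\tau,\tau'$ have $n-j$ syllables each. Then
$$g=\gamma^{-1}\tau^{-1}x^{a'-a}\tau'\gamma'$$
is a reduced word with $2(n-j+k)+1$ syllables. So there are at most $N(2(n-j+k)+1)$ choices of $g$.

The element $g$ determines $\gamma,\gamma'$ and $\tau$, and the quadruple is then determined by $\sigma$. If $\sigma_1,\sigma_2\in S$ both end in $\tau$, then $\sigma_1\sigma_2^{-1}$ has at most $2j$ syllables and $|\sigma_1\sigma_2^{-1}|\le2$. So there are at most $N(2j)$ choices of $\sigma$.

Since $N(m)\ll_\varepsilon e^{(\beta+\varepsilon)m}$ for every $\varepsilon>0$, we obtain
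$$Q\le e^{2\beta n}+\sum_{j=1}^nN(2j)\,N(2(n-j+k)+1)\le e^{2\beta n+o(n)}e^{2\beta k}.$$
This contradicts (3), because $K>e^\beta$ and $k\sim\theta n$. ∎

## 4. The setting for Theorem B

### Reductions

Since $\delta>1/2$, the group $\Gamma_0$ is non-elementary. Hence $\Gamma$ is dense in $G$ and contains an elliptic element of infinite order. So there is a finite set $\mathcal P$ of primes such that $\Gamma\cap\mathrm{SL}_2(\mathbb Z[1/p:p\in\mathcal P])$ is non-discrete. Choose $\mathcal P$ minimal.

To prove the first assertion of Theorem B, we may replace $\Gamma$ by this intersection. We may then pass to its principal congruence subgroup modulo an odd prime outside $\mathcal P$. Now $\Gamma$ is dense and torsion-free, and $\delta$ is unchanged.

Let $T_p$ be the Bruhat–Tits tree, and let $o_p$ be the vertex fixed by $\mathrm{SL}_2(\mathbb Z_p)$. If $\operatorname{den}g$ denotes the least common denominator of the entries of $g$, then
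$$d(o_p,go_p)=2v_p(\operatorname{den}g).$$
By minimality of $\mathcal P$, the stabilizer of $o_p$ in $\Gamma$ is discrete in $G$ for every $p\in\mathcal P$. Therefore
$$g\mapsto go_p\ \text{ has fibres of size $O_\rho(1)$ on }\ \{g\in\Gamma:|g|\le\rho\}.\tag{4}$$
From now on $p$ ranges over $\mathcal P$, and denominators are products of primes in $\mathcal P$.

### The growth exponent

Put
$$\Gamma(n)=\{g\in\Gamma:\operatorname{den}g=n\},\qquad N_\rho(n)=\#\{g\in\Gamma(n):|g|\le\rho\}.$$
Let $\Sigma_n$ be the product over $p$ of the spheres of radius $2v_p(n)$ about $o_p$. Then $\#\Sigma_n\asymp n^2$, so $N_\rho(n)\ll_\rho n^2$. We now let
$$\beta=\limsup_{x\to\infty}\frac{\log\sum_{n\le x}N_\rho(n)}{\log x}.$$
By (2) this is independent of $\rho\ge1$. Using Lemma 2, we have $0<\beta\le2$.

Only $(\log x)^{O(1)}$ denominators are at most $x$. So there is a sequence $\mathcal N$ of integers $n\to\infty$ along which
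$$N_1(n)=n^{\beta+o(1)}.$$
By (4), every $v_p(n)$ tends to infinity along any sequence on which $N_\rho(n)\to\infty$.

### Two facts about $\Gamma_0$

We use the Bishop–Jones theorem in the form of [DSU, Theorem 1.2.1].

**(BJ)** *For $0<s<\delta$ there is a probability measure $\nu$ on $\partial\mathbb H$ with two properties. First, $\nu$ is $s$-regular: an arc of length $\rho\le 1$ centred on $\operatorname{supp}\nu$ has measure $\asymp\rho^s$. Second, the rays $[o,\xi)$ with $\xi\in\operatorname{supp}\nu$ all lie in one bounded neighbourhood of $\Gamma_0o$.*

In particular, $A_R=\{\gamma\in\Gamma_0:|\gamma|\le R\}$ satisfies $\#A_R=e^{\delta R+o(R)}$.

**Lemma 3.** *Fix $c>0$. Let $V\ge0$ be a measurable $\Gamma_0$-invariant function on $\mathbb H$ that vanishes within distance $ct$ of $\Gamma_0o$. If $R=t+O(1)$, then as $t\to\infty$,*
$$\int_{B(o,R)}V\le\exp\Bigl(\Bigl(\delta-\frac{(2\delta-1)c^2}4+o(1)\Bigr)t\Bigr)\,\|V\|_{L^2(\Gamma_0\backslash\mathbb H)}.$$

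*Proof.* The bottom of the spectrum of the Laplacian on $\Gamma_0\backslash\mathbb H$ is $\delta(1-\delta)$ [Su]. Let $P_\tau$ be the heat semigroup, and put $f=\sum_{\gamma\in\Gamma_0}1_{\gamma B}$. The Davies–Gaffney inequality [Gr, Ch. 12] gives
$$\langle P_\tau f,V\rangle\le \exp\Bigl(-\delta(1-\delta)\tau-\frac{(ct-1)^2}{4\tau}\Bigr)\|f\|_2\|V\|_2 .$$
Take $\tau=t/(2\delta-1)$. By [DM], the heat kernel of $\mathbb H$ at distances at most $R+1$ is at least
$$\exp\bigl(-\tau/4-t/2-t^2/(4\tau)-o(t)\bigr).$$
Unfolding shows that $\langle P_\tau f,V\rangle$ is at least this quantity times $\int_{B(o,R)}V$. The lemma follows from the identity
$$\tau/4+t/2+t^2/(4\tau)-\delta(1-\delta)\tau=\delta t.\qquad∎$$

## 5. An entropy estimate

For a random point $X$ of the circle $\partial\mathbb H$, or of $G\subset\mathbb R^4$, let $H_t(X)$ be its Shannon entropy with respect to a grid of mesh $\asymp e^{-t}$. The choice of grid affects this by $O(1)$.

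**Lemma 4.** *Let $1/2<s<1$ and $0<\theta\le1$. Let $\xi\in\partial\mathbb H$ have an $s$-regular law $\nu$, and let $\mathcal K\subset G$ be compact. There is a random element $b\in\Gamma$, taking finitely many values, such that the following holds for all large $t$.*

*If $h\in\mathcal K$ is random, $h,b,\xi$ are independent, and $H_t(h)\ge\theta t$, then*
$$H_t(hb\xi)\ge\Bigl(s+\frac{(1-s)\theta^2}{100}\Bigr)t .$$

*Proof.* After conjugating by a rotation, we may assume that $\operatorname{supp}\nu$ is a compact subset of $\mathbb R$. Let $M$ be a large integer. Implied constants in this proof depend only on $\nu$ and $\mathcal K$.

Let $(\kappa,\tau)$ be uniform in $[1,2]^2$. By density, choose $b=b(\kappa,\tau)$ measurably from a finite subset of $\Gamma$, within $1/M$ of the matrix of $x\mapsto\kappa x+\tau$.

Put $Z=hb\xi$ and $J=\lfloor t/\log M\rfloor$. Let $Z_j,Q_j,I_j$ be the cells containing $Z,h,\xi$ in nested grids of mesh $M^{-j}$.

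**One scale.** Fix $1\le j<J$ and put $\rho=M^{-j-1}$. Let $(h',\xi')$ be a conditionally independent copy of $(h,\xi)$ given $(Q_j,I_j)$.

Given $W=(Q_j,I_j,\kappa,\tau)$, the cell $Z_j$ has $O(1)$ possible values. Together with Jensen's inequality, this gives
$$H(Z_{j+1}\mid Z_j)\ge H(Z_{j+1}\mid W)-O(1)\ge-\mathbb E\log\Pi-O(1),\tag{5}$$
where
$$\Pi=\Pr\bigl(hb\xi\text{ and }h'b\xi'\text{ lie in the same cell of mesh }\rho\ \big|\ h,I_j\bigr).$$

Put $g=h'^{-1}h$ and $\phi(x)=gx-x$. Since $\|g-I\|\ll M^{-j}$, we have $|\phi'|\ll M^{-j}$ on the relevant bounded interval. With $x=\kappa\xi+\tau$, the event defining $\Pi$ therefore implies
$$|\phi(x)+\kappa(\xi-\xi')|\le C\rho.\tag{6}$$
For fixed $\xi$, the pair $(x,\kappa)$ has bounded density on a bounded set.

Fix $x$ as well, and put $v=|\phi(x)|$. The set of $(\kappa,\xi')$ satisfying (6) always has $d\kappa\,d\nu$-measure $O(\rho^s)$. If $v>2C\rho$, then (6) forces $|\xi-\xi'|\asymp v$ and confines $\kappa$ to an interval of length $O(\rho/v)$. The measure is then $O(v^s\rho/v)$. In all cases it is
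$$\ll\rho^s\min\{1,(\rho/v)^{1-s}\}.$$

The function $\phi$ is a polynomial of degree at most 2 and norm $\asymp\|h-h'\|$, divided by a function of size $\asymp1$. Because $1-s<1/2$, integration over a bounded interval gives
$$\int|\phi(x)|^{-(1-s)}dx\ll\|h-h'\|^{-(1-s)}.$$
Hence
$$\Pi\ll\frac{\rho^s}{\nu(I_j)}\Phi_j,\qquad\text{where}\quad\Phi_j=\mathbb E\Bigl[\min\bigl\{1,(\rho/\|h-h'\|)^{1-s}\bigr\}\Bigm|h\Bigr].$$
The support of $\nu$ meets $O(M^{js})$ cells of mesh $M^{-j}$, so $-\mathbb E\log\nu(I_j)\le js\log M+O(1)$. Thus (5) gives
$$H(Z_{j+1}\mid Z_j)\ge s\log M-\mathbb E\log\Phi_j-O(1).\tag{7}$$

**Summing over scales.** Put $D=M^{\theta/10}$. Call $h$ *spread at scale $j$* if
$$\Pr(\|h-h'\|\le D\rho\mid h)<1/D,$$
and let $w_j$ be the probability of this event. We always have $\Phi_j\le1$. If $h$ is spread, then $\Phi_j\le2D^{-(1-s)}$.

In each cube $Q_j$, the points that are not spread are covered by at most $D$ balls of radius $2D\rho$. They therefore meet $O(D^5)$ of the $M^4$ subcubes. Hence
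$$H(Q_{j+1}\mid Q_j)\le(\theta/2+4w_j)\log M+O(1).$$
Sum over $j$ and use $H_t(h)\ge\theta t$. If $M$ and then $t$ are large, this gives $\sum_jw_j\ge\theta J/9$. Summing (7) now yields
$$H_t(Z)\ge(J-1)s\log M+\frac{(1-s)\theta^2}{90}J\log M-O(J).$$
This proves the lemma when $M$ and then $t$ are large. ∎

## 6. The critical exponent is 1

**Proposition 5.** $\delta=1$.

*Proof.* Suppose that $\delta<1$. Put
$$\theta=\beta/2,\qquad c=(1-\delta)\theta^2/400.$$
Choose $s\in(1/2,\delta)$ and a positive integer $m_0$ such that
$$\delta-s+\frac1{m_0}<\frac{(2\delta-1)c^2}4.\tag{8}$$
In particular $s>\delta-c$. Let $n\to\infty$ in $\mathcal N$, and put $t=m_0\log n$.

We construct a random point that is often far from $\Gamma_0o$, and show that its density violates Lemma 3.

**Step 1: blocks with bounded cancellation.** There are a constant $C_0$ and sets $S_n\subset\Gamma(n)$ with $\#S_n=n^{\beta+o(1)}$ such that, for all $h,h'\in S_n$ and all $p$:

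- $|h|\le C_0$;
- the segments $[o_p,h^{-1}o_p]$ and $[o_p,h'o_p]$ overlap in length at most $C_0$.

To see this, note that $\Gamma_0$ is Zariski dense, so it is not a finite union of cosets of solvable subgroups. Thus for every tuple $(\zeta_p,\zeta'_p)_p\in\prod_p(\partial T_p)^2$, some $f\in\Gamma_0$ satisfies $f\zeta_p\neq\zeta'_p$ for all $p$. By compactness, finitely many $f$ suffice, and the corresponding rays separate before a uniform depth.

Partition $\{h\in\Gamma(n):|h|\le1\}$ according to the initial segments of that depth of all $[o_p,h^{\pm1}o_p]$. Take the largest class and multiply it on the left by the appropriate $f$. This gives $S_n$.

**Step 2: a random point.** Take the following independent random variables:

- $\xi$, with the law $\nu$ given by (BJ);
- $b$, given by Lemma 4 for $\mathcal K=\{g:|g|\le m_0C_0\}$;
- $h_1,h_2,\dots$, uniform in $S_n$;
- $z_0$, uniform in $B$.

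Choose $\gamma=\gamma(\xi)\in\Gamma_0$ so that $\gamma o$ is within $O(1)$ of the point at distance $t$ along $[o,\xi)$. By regularity, each value of $\gamma$ has probability $O(e^{-st})$. Put
$$a_m=h_m\cdots h_1b\gamma,\qquad Y_m=a_mz_0 .$$
The index $m$ will stay bounded as $n\to\infty$.

For $m\ge2$, let $\pi_p(a_m)$ be the vertex of $[o_p,a_mo_p]$ at distance $2v_p(n)$ from $o_p$. The element $\gamma$ fixes $o_p$, the element $b$ moves it a bounded distance, and $v_p(n)\to\infty$. So Step 1 shows that, for large $n$, the vertex $\pi_p(a_m)$ is within $2C_0$ of $h_mo_p$. By (4),
$$\text{for each $p$, the vertex $\pi_p(a_m)$ determines $h_m$ up to $C_1$ choices,}\tag{9}$$
where $C_1$ is independent of $m$ and $n$.

Removing one factor at a time, we see that an element has $O_m(1)$ representations as $h_m\cdots h_1b\gamma$, and likewise as $h_m\cdots h_1$. Consequently
$$\max_a\Pr(a_m=a)\le n^{-m\beta+o(1)}e^{-st}.\tag{10}$$

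The product $h=h_{m_0}\cdots h_1$ has entries in $n^{-m_0}\mathbb Z=e^{-t}\mathbb Z$. Hence $H_t(h)\ge(\beta-o(1))t\ge\theta t$. Lemma 4 gives
$$H_t(hb\xi)\ge(s+4c)t\ge(\delta+3c)t .$$

Write $\operatorname{Ent}$ for differential entropy with respect to hyperbolic area. The point $Y_{m_0}$ is within $O(1)$ of the point at distance $t$ along $[o,hb\xi)$. It therefore determines the $e^{-t}$-cell of $hb\xi$ up to $O(1)$ choices. Given that cell, the density of $Y_{m_0}$ is at most $1/\operatorname{vol}B$. It follows that
$$\operatorname{Ent}(Y_{m_0})\ge(\delta+3c)t-O(1).$$

Since $h_m$ preserves area and is independent of $Y_{m-1}$, the mutual information satisfies
$$I(h_m;Y_m)=\operatorname{Ent}(Y_m)-\operatorname{Ent}(Y_{m-1})\ge0 .$$
Also $Y_m\in B(o,t+O_m(1))$, so $\operatorname{Ent}(Y_m)\le t+O_m(1)$. Thus, for any fixed $m_1$ and all large $n$, some $m\in(m_0,m_0+m_1]$ satisfies
$$I(h_m;Y_m)\le t/m_1,\qquad\operatorname{Ent}(Y_m)\ge(\delta+3c)t-O(1).\tag{11}$$
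Fix such an $m$ and write $Y=Y_m$.

**Step 3: good far points.** Call a point $z$ *good* if, conditionally on $Y=z$, every value of every $\pi_p(a_m)$ has probability at most $1/(2\#\mathcal P)$.

If $z$ is not good, then by (9) some value of $h_m$ has conditional probability at least $c_1=1/(2C_1\#\mathcal P)$. The entropy of $h_m$ given $Y=z$ is then at most $(1-c_1)\log\#S_n+\log2$. By (11),
$$\Pr(Y\text{ is not good})\le\frac{t/m_1}{c_1\log\#S_n-\log2}=\frac{m_0}{c_1\beta m_1}+o(1).$$
Fix $m_1$ so large that this is eventually less than $c/4$.

Call $z$ *far* if $d(z,\Gamma_0o)>ct$. For large $t$, the points of $B(o,t+O(1))$ that are not far have total area at most
$$O(e^{ct})\,\#A_{t+ct+O(1)}\le e^{(\delta+2c)t}.$$
Therefore
$$\operatorname{Ent}(Y)\le(\delta+2c)t+t\Pr(Y\text{ is far})+O(1).$$
By (11), $Y$ is far with probability at least $c-o(1)$.

Let $u$ be the density of $Y$, multiplied by the indicator of the set of good far points. For large $n$ we have shown that
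$$\int_{\mathbb H}u\ge c/2.\tag{12}$$

**Step 4: an $L^2$ bound.** Put $V(z)=\max_{f\in\Gamma_0}u(fz)$. Choose a Borel fundamental domain $\mathcal D$ for $\Gamma_0$ on which $V=u$.

Call two values $a,a'$ of $a_m$ *separated* if $\pi_p(a)\ne\pi_p(a')$ for all $p$. Given that $Y$ equals a good point, two independent copies of $a_m$ are separated with probability at least $1/2$. Using (10), we get
$$\|V\|_2^2=\int_{\mathcal D}u^2\le n^{-2m\beta+o(1)}e^{-2st}\sum_{a,a'\text{ separated}}\operatorname{vol}(\mathcal D\cap aB\cap a'B).\tag{13}$$

In a nonzero term, $g=a^{-1}a'$ satisfies $|g|\le2$ and $\operatorname{den}g\ll n^{2m}$. There are at most $n^{2m\beta+o(1)}$ such elements $g$.

Fix one. Separation implies that $o_p$ is within $2v_p(n)$ of $[ao_p,a'o_p]$. Equivalently, $a^{-1}o_p$ is within $2v_p(n)$ of $[o_p,go_p]$, a segment of length $O(\log n)$. So the tuple $(a^{-1}o_p)_p$ has at most $n^{2+o(1)}$ possible values.

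This tuple determines the coset $\Gamma_0a$. The sum of $\operatorname{vol}(\mathcal D\cap aB)$ over one coset is $\operatorname{vol}B$. Hence the sum in (13) is at most $n^{2m\beta+2+o(1)}$, and
$$\|V\|_2\le\exp\bigl((-s+1/m_0+o(1))t\bigr).$$

The function $V$ vanishes within distance $ct$ of $\Gamma_0o$. By Lemma 3 and (8),
$$\int_{\mathbb H} u\le\int_{B(o,t+O(1))}V\longrightarrow0.$$
This contradicts (12). ∎

## 7. Completion of the proof of Theorem B

We now know that $\#A_R=e^{R+o(R)}$. For $h\in\Gamma$ put
$$M_R(h)=\#\{(\gamma,\gamma')\in A_R^2:|\gamma^{-1}h\gamma'|\le1\}.$$

**Lemma 6.** *Let $E$ consist of the elements with $|h|\le2$ in a $\Gamma_0$-bi-invariant subset of $\Gamma(m)$. Then, uniformly in $E$, $m$ and $R\ge1$,*
$$\sum_{h\in E}M_R(h)\ll\#E\,\Bigl(e^R\frac{N_2(m)}{m^2}+e^{3R/4}\Bigr).$$

*Proof.* Let $X\subset\Sigma_m$ be the image of $E$ under $h\mapsto(ho_p)_p$. This map has bounded fibres. A triple $(h,\gamma,\gamma')$ counted on the left is determined by $\gamma$, $h$ and the element $\gamma^{-1}h\gamma'\in E$. So the left side is
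$$\ll\sum_{\gamma\in\mathrm{SL}_2(\mathbb Z),\ |\gamma|\le R}\#(\gamma X\cap X).\tag{14}$$

Since $\Sigma_m\cong\mathbb P^1(\mathbb Z/m^2\mathbb Z)$, the quotient $\mathrm{SL}_2(\mathbb Z)\backslash(\mathbb H\times\Sigma_m)$ is the modular curve $Y_0(m^2)$. Its area is $\asymp m^2$. Let $f$ be the periodization of $1_{B\times X}$. Then $\|f\|_1\ll\#X$ and $\|f\|_2^2\ll\#X$.

The sum (14) is $\ll\langle\mathcal Af,f\rangle$, where $\mathcal A$ integrates over discs of radius $R+2$. On constants, $\mathcal A$ has eigenvalue $O(e^R)$. On their orthogonal complement the Laplace spectrum lies in $[3/16,\infty)$ by Selberg's theorem [Sel], so $\mathcal A$ has norm $O(e^{3R/4})$ there. Thus
$$\langle\mathcal Af,f\rangle\ll e^R(\#X)^2/m^2+e^{3R/4}\#X.\qquad∎$$

**Lemma 7.** $\beta=2$.

*Proof.* Let $n\in\mathcal N$, $S=\{\sigma\in\Gamma(n):|\sigma|\le1\}$ and $R=\log n$. Lemma 1 gives
$$\sum_{\sigma,\sigma'\in S}M_R(\sigma^{-1}\sigma')\ge n^{2\beta+1-o(1)}.$$

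Suppose that $\sigma^{-1}\sigma'=h\in\Gamma(m)$. Then $\sigma^{-1}o_p$ is at distance $2v_p(n)$ from both $o_p$ and $ho_p$. It is therefore at distance $2v_p(n)-v_p(m)$ from their midpoint. It follows that $m\mid n^2$.

It also follows that, for two such representations of $h$, the element $\sigma_1\sigma_2^{-1}$ has denominator dividing $n^2/m$. Moreover $|\sigma_1\sigma_2^{-1}|\le2$. Combining this with the trivial bound $\#S$, we see that $h$ has at most $n^{o(1)}\min(n,n^2/m)^\beta$ representations.

Lemma 6 now gives
$$
\begin{aligned}
n^{2\beta+1-o(1)}&\le\sum_{m\mid n^2}\min(n,n^2/m)^\beta\bigl(n\,m^{2\beta-2}+n^{3/4}m^\beta\bigr)\\
&\le n^{2\beta+1+o(1)}\bigl(n^{-\beta}+n^{\beta-2}+n^{-1/4}\bigr).
\end{aligned}
$$
Since $0<\beta\le2$, this forces $\beta=2$. ∎

**Lemma 8.** $\limsup_{m\to\infty}N_2(m)/m^2>0$.

*Proof.* For $n\in\mathcal N$ put
$$w(h)=\#\{\Gamma_0a\subset\Gamma(n):ah\in\Gamma(n)\},\qquad W=\sum_{h\in\Gamma,\ |h|\le2}w(h).$$
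The function $w$ is $\Gamma_0$-bi-invariant, and $w\le\#\Sigma_n\ll n^2$. Each coset contains $O(1)$ elements with $|a|\le1$. So Lemma 7 gives $W\gg N_1(n)^2=n^{4-o(1)}$.

For $z\in\mathbb H$ let $C_z=\{a\in\Gamma(n):z\in aB\}$. For any function $\Phi\ge0$ on $\Gamma$, unfolding gives
$$\int_{\Gamma_0\backslash\mathbb H}\ \sum_{a,a'\in C_z}\Phi(a^{-1}a')\,dz=\sum_hw(h)\Phi(h)\operatorname{vol}(B\cap hB).\tag{15}$$

Define $C'_z$ in the same way with balls of radius 2. The corresponding identity gives $W\ll\int(\#C'_z)^2$. Also $\#C'_z\ll\int_{B(z,3)}\#C_y\,dy$, and integration over discs of radius 3 is bounded on $L^2(\Gamma_0\backslash\mathbb H)$. Hence $W\ll\int(\#C_z)^2$.

Apply Lemma 1 to each $C_z$, and then (15) with $\Phi=M_R$. Next apply Lemma 6 to each double coset. We obtain
$$e^{-R}(\#A_R)^2\,W\ll\sum_{|h|\le2}w(h)M_R(h)\ll\sum_{|h|\le2}w(h)\Bigl(e^R\frac{N_2(\operatorname{den}h)}{(\operatorname{den}h)^2}+e^{3R/4}\Bigr),$$
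with constants independent of $n$ and $R$.

Suppose that $N_2(m)/m^2\to0$. Any fixed finite set of elements $h$ has total weight $O(n^2)=o(W)$. Divide by $W$ and let $n\to\infty$ with $R$ fixed. This gives $(\#A_R)^2\ll e^{7R/4}$ for all $R\geq 1$, contradicting $\delta=1$. ∎

**Proof of the first assertion.** Put
$$\widehat G=\prod_{p\in\mathcal P}\mathrm{SL}_2(\mathbb Q_p),\qquad \widehat K=\prod_{p\in\mathcal P}\mathrm{SL}_2(\mathbb Z_p).$$
The group $\Gamma$ is discrete in $G\times\widehat G$. Let $\varpi$ be the representation of $\widehat G$ on $L^2(\Gamma\backslash(G\times\widehat G))$ by right translation. Let $f$ be the periodization of the indicator of $\Omega\times\widehat K$, where $\Omega=\{g\in G:|g|\le3\}$.

For $d_m=\operatorname{diag}(m,1/m)$ we have $\Gamma\cap\widehat Kd_m\widehat K=\Gamma(m)$. Unfolding gives
$$\langle\varpi(d_m)f,f\rangle=\frac1{\#\Sigma_m}\sum_{h\in\Gamma(m)}\operatorname{vol}(\Omega\cap h\Omega)\gg\frac{N_2(m)}{m^2}.$$
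By Lemma 8, this stays bounded away from zero along a sequence $m\to\infty$. By (4), $d_m$ tends to infinity in every factor along that sequence.

The Howe–Moore theorem [HM] says that matrix coefficients tend to zero along such a sequence unless there is a nonzero $\widehat G$-invariant vector. So such a vector exists. It is a $\Gamma$-invariant measurable function on $G$, and is therefore constant, since $\Gamma$ is dense.

Thus $\Gamma\backslash(G\times\widehat G)$ has finite volume. So does its open subset $\Gamma_0\backslash(G\times\widehat K)$. Hence $\Gamma_0$ is a lattice in $G$ and has finite index in $\mathrm{SL}_2(\mathbb Z)$.

**Proof of the second assertion.** This deduction is standard (compare [BFML]). Return to the original group $\Gamma$, now finitely generated. A finite-index subgroup $\Gamma'$ lies in $\Lambda=\mathrm{SL}_2(\mathbb Z[1/r])$.

By the first assertion, the closure of $\Gamma'$ in $\prod_{p\mid r}\mathrm{SL}_2(\mathbb Q_p)$ is open. Its intersection with each factor is an open subgroup with unbounded normalizer, so it is noncompact. A noncompact open subgroup of $\mathrm{SL}_2(\mathbb Q_p)$ is the whole group [Pr]. Hence $\Gamma'$ is dense in the product.

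It follows that $\Lambda=\Gamma'\,\mathrm{SL}_2(\mathbb Z)$. Therefore
$$[\Lambda:\Gamma']=[\mathrm{SL}_2(\mathbb Z):\Gamma'\cap\mathrm{SL}_2(\mathbb Z)]<\infty.\qquad∎$$

## 8. The corollaries

### Proof of Corollary C

(1) A non-solvable group $\Gamma$ containing a nontrivial unipotent contains two unipotents with different fixed points. Every rational unipotent has a positive power in $\mathrm{SL}_2(\mathbb Z)$. So $\Gamma_0$ is non-elementary and contains a parabolic element. By Beardon's theorem [Be], such a group has $\delta>1/2$. If $\Gamma$ is non-discrete, Theorem B applies.

(2) The group $\Delta_q$ contains elements of traces $2\pm q$. One of them is elliptic with non-integral rational trace, so $\Delta_q$ is non-discrete. These traces also show that $\Delta_q$ is unbounded at every $p\mid r$. By Theorem B, applied as in part 1, it has finite index in $\mathrm{SL}_2(\mathbb Z[1/r])$.

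By the congruence subgroup property [Ser], $\Delta_q$ contains the principal congruence subgroup of some level $m$ prime to $r$. We may assume that $s\mid m$. It remains to compare the two groups in the statement modulo $m$.

The image of $\Delta_q$ is generated by all $U(sx)$ and $L(x)$ with $x\in\mathbb Z/m\mathbb Z$. By the Chinese remainder theorem, we may work modulo a power of a single prime $p$.

If $p\nmid s$, these elements generate all of $\mathrm{SL}_2$. If $p\mid s$, every matrix satisfying the stated congruences factors as
$$\begin{pmatrix}a&b\\c&d\end{pmatrix}=L(c/a)\operatorname{diag}(a,a^{-1})\,U(b/a).$$
Applying this to $U(s)L(x)$ shows that the image contains $\operatorname{diag}(a,a^{-1})$ for every $a=1+sx$. So it contains every such matrix. The reverse inclusion is clear. ∎

### Proof of Corollary D

Conjugation by $\operatorname{diag}(1/\alpha,1)$ takes $U(\alpha^2),L(1)$ to $U(\alpha),L(\alpha)$. Let $\Delta'$ be the group generated by the latter pair.

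(1) The case $|\alpha|\ge2$ is [Ma, §3.3]. Let $|\alpha|<2$. Theorem A gives a nontrivial cyclically reduced relation between $U(\alpha)$ and $L(\alpha)$. By identity (1), it yields a $\lambda$-quiddity cycle over $\alpha\mathbb Z$ with no zero term.

Call a cycle *trivial* if $c_1\iota\,c_2\iota\cdots c_m\iota=1$ in the free product $\alpha\mathbb Z*\langle\iota\mid\iota^2\rangle$. The cycle $(0,0)$ and the quadrilaterals are trivial. A cycle with no zero term is not.

Triviality is preserved by rotation and reversal. It is also preserved by Cuntz's sum $\oplus$, because the computation in [Cu, Lemma 2.7] holds in this free product once signs are dropped. A nontrivial cycle of minimal length is therefore irreducible, and it is not one of the quadrilaterals.

(2) We have $\eta(c)\eta(0)\eta(-c)\eta(0)=I$. So every finite sequence in $\alpha\mathbb Z$ extends to arbitrarily long $\lambda$-quiddity cycles. The frieze entries are therefore exactly the upper-left entries of the group
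$$\langle\eta(\alpha\mathbb Z)\rangle=\pm\Delta'\cup\pm\Delta'\eta(0).$$
These are the numbers $\pm a$ and $\pm b/\alpha$, where $(a,b)$ is the top row of an element of $\Delta_{\alpha^2}$. By Corollary C, $a$ ranges over $1+s\mathbb Z[1/r]$, and $b$ ranges over $s\mathbb Z[1/r]=\alpha^2\mathbb Z[1/r]$. ∎
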